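\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\mathfrak H}
\newcommand{\rS}{\mathcal S}
\newcommand{\rD}{\mathcal D}
\newcommand{\rV}{\mathcal V}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Symmetries of differential equations and Shimura curves]{Algebraic symmetries of linear differential equations and Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

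\begin{abstract}
Casale, Freitag and Nagloo asked whether arithmetic Fuchsian groups account for every failure of $\aleph_0$-categoricity among geometrically trivial strongly minimal differential equations. We consider semisimple connections on complex curves, of any rank and with arbitrary singularities, whose Galois group is not virtually solvable. We prove that such a connection is preserved by infinitely many algebraic correspondences if and only if it comes from a Shimura curve. This answers the question for all Schwarzian equations. We also deduce that a semisimple connection preserved by a correspondence without invariant pluricanonical forms is of geometric origin, and we give an application to power series satisfying both a differential and a functional equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For curves uniformized by the upper half-plane $\HH$, the commensurator criterion of Margulis reads as follows.

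\begin{thm}[\cite{Mar}, see also \cite{MocS}]\label{thm:Margulis}
Let $\Delta\subset\PSL_2(\R)$ be a torsion-free lattice. The curve $\Delta\backslash\HH$ has infinitely many finite \'etale self-correspondences if and only if $\Delta$ is arithmetic.
\end{thm}

These correspondences preserve the differential equation of the uniformizing map. It is an instance of the \emph{Schwarzian equation}
\begin{equation}\label{eq:Schwarz}
\Bigl(\frac{y''}{y'}\Bigr)'-\frac12\Bigl(\frac{y''}{y'}\Bigr)^2+R(y)\,y'^2=0,\qquad R\in\C(y).
\end{equation}
We always assume that the linear equation $\psi''+\frac12R\psi=0$ has differential Galois group $\SL_2$. Call an irreducible plane curve \emph{special} if it is locally parametrized by a pair $(y_1(t),y_2(t))$ of non-constant solutions of \eqref{eq:Schwarz}. By \cite{CFN} and \cite{BCFN}, equation \eqref{eq:Schwarz} defines a geometrically trivial strongly minimal set in a differentially closed field, and any algebraic dependence between two solutions is given by a special curve. This set is therefore $\aleph_0$-categorical exactly when the special curves are finite in number.

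Freitag and Scanlon \cite{FS} found the first geometrically trivial strongly minimal equation that is not $\aleph_0$-categorical: the equation of the $j$-function. Casale, Freitag and Nagloo showed that the uniformizing equation of a Fuchsian lattice of genus zero is another example precisely when the lattice is arithmetic, and they raised the following question.

\begin{ques}[Casale--Freitag--Nagloo \cite{CFN}]\label{ques}
In a differentially closed field of characteristic zero, does every geometrically trivial strongly minimal set which is not $\aleph_0$-categorical arise from an arithmetic Fuchsian group?
\end{ques}

Besides uniformizing equations, the triangle equations with generic parameters are treated in \cite{BCFN}. For a general $R$, Theorem \ref{thm:Margulis} does not apply. The monodromy need not be discrete or real, the singularities may be irregular, and special curves may be ramified. To our knowledge, Question \ref{ques} was open for the equations \eqref{eq:Schwarz}. We settle it for all of them, as a case of a classification valid for linear equations of any order. We make no claim about strongly minimal sets of other kinds.

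\subsection{Connections with infinitely many symmetries}
Let $X$ be a smooth projective complex curve. A \emph{connection} on $X$ is a finite-dimensional differential module $E$ over $\C(X)$; no condition is put on its singularities. We write $G(E)$ for its differential Galois group and $G^\circ(E)$ for the identity component.

A \emph{correspondence} on $X$ is an irreducible curve $Z\subset X\times X$ dominating both factors. The letters $f,g$ denote the two projections to $X$ from the normalization of $Z$, or from a cover of it. We call $Z$ a \emph{symmetry} of $E$ if $f^*E\simeq g^*E$ on some such cover, and we write $\rS(E)$ for the set of symmetries.

Here is the basic example. Let $F$ be a totally real number field, let $B$ be a quaternion algebra over $F$ split at exactly one real place, and let $H$ be the $\Q$-group of elements of $B$ of reduced norm one. A torsion-free arithmetic subgroup $\Gamma\subset H(\Q)$ acts on $\HH$, and we call the smooth compactification $Y_\Gamma$ of $\Gamma\backslash\HH$ a \emph{Shimura curve}. An algebraic representation of $H_\C\simeq\SL_2^{[F:\Q]}$ restricts to $\Gamma$ and defines a regular singular connection on $Y_\Gamma$. Such connections are called \emph{automorphic}. Every Hecke correspondence is a symmetry of them.

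\begin{thm}\label{thm:main}
Let $E$ be a semisimple connection on a curve $X$ such that $G^\circ(E)$ is not solvable. The following are equivalent:
\begin{enumerate}[$(i)$]
\item $\rS(E)$ is infinite;
\item there exist a cover $p\colon X'\to X$, a cover $\pi\colon X'\to Y_\Gamma$ of a Shimura curve, and an automorphic connection $\rV$ on $Y_\Gamma$ with $p^*E\simeq\pi^*\rV$.
\end{enumerate}
In that case, one can choose $p$ and $\pi$ so that the symmetries of $p^*E$ are exactly the correspondences lying over Hecke correspondences of $Y_\Gamma$.
\end{thm}

The proof is completed in \S\ref{sect:Shimura}. It is organized around the following notion. A \emph{form} on $X$ is a non-zero meromorphic section $q$ of $K_X^{\otimes k}$ for some $k\geq1$. It is \emph{invariant} under $Z$ if $f^*q=g^*q$. We show in \S\ref{sect:with} that infinitely many symmetries of $E$ cannot share an invariant form. In \S\ref{sect:without} we apply this to three characteristic polynomials: that of the $p$-curvature, that of a harmonic map to a building, and that of a Higgs field. Their vanishing makes $E$ regular singular, integral and a variation of Hodge structure. The image of the period map then turns out to be a Shimura curve.

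The passage from rigidity to integrality and Hodge structures follows Simpson \cite{Sim92} and Corlette--Simpson \cite{CS}, and the characteristic polynomial of the $p$-curvature is used for rigid connections by Esnault--Groechenig \cite{EG}. Invariant forms were studied for \'etale correspondences by Krishnamoorthy \cite{Kri}. Clozel and Ullmo \cite{CU} characterized the Hecke correspondences of a given Shimura curve by the invariance of the hyperbolic measure.

Say that a connection is \emph{of geometric origin} if it is a direct sum of summands of Gauss--Manin connections of smooth projective families over a dense open subset of $X$. The next statement needs only one correspondence, and no assumption on the Galois group.

\begin{thm}\label{thm:geom}
Let $E$ be a semisimple connection on a curve. If some symmetry of $E$ has no invariant form, then $E$ is of geometric origin.
\end{thm}

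\subsection{Schwarzian equations}
In rank two we obtain the announced answer to Question \ref{ques}.

\begin{thm}\label{thm:Schwarz}
Equation \eqref{eq:Schwarz} has infinitely many special curves if and only if it has a non-constant solution which is algebraic over the field of automorphic functions of an arithmetic Fuchsian group. In all other cases it defines an $\aleph_0$-categorical set.
\end{thm}

The proof is given in \S\ref{subsect:Schwarz}.

\subsection{Functional equations}
By results of Ramis \cite{Ram} and B\'ezivin \cite{Bez}, unified by Sch\"afke and Singer \cite{SS}, linear differential equations have very few solutions in common with linear functional equations for $x\mapsto cx$ or $x\mapsto x^d$. An algebraic substitution allows more. For $h={}_2F_1(\frac12,\frac12;1;x)$, Landen's transformation gives
\[
h(x)=\frac{2}{1+\sqrt{1-x}}\;h\Bigl(\Bigl(\frac{1-\sqrt{1-x}}{1+\sqrt{1-x}}\Bigr)^{2}\Bigr),
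\]
and the substitution is a branch of a modular correspondence. We show in \S\ref{subsect:functional} that all non-Liouvillian examples are of this nature.

\begin{cor}\label{cor:functional}
Let $\varphi\in x\C[[x]]$ be a non-zero algebraic series, none of whose iterates $\varphi^{\circ j}$, $j\geq1$, equals $x$. Let $h\in\C[[x]]$ satisfy a non-trivial linear differential equation and a non-trivial relation $\sum_{j=0}^m a_j\cdot (h\circ\varphi^{\circ j})=0$, both with algebraic coefficients. If $h$ is not Liouvillian, then there is a non-constant algebraic function $\pi$ with values in a Shimura curve such that $(\pi(x),\pi(\varphi(x)))$ lies on a Hecke correspondence.
\end{cor}

\medskip
\noindent\textbf{Conventions.} Unless stated otherwise, curves are complex, smooth, projective and connected. A \emph{cover} is a non-constant morphism of curves, possibly ramified. Isomorphisms of connections are isomorphisms over the function field. We identify regular singular connections with local systems on dense open subsets \cite{Del70}. For differential Galois theory we refer to \cite{vdPS}. Variations of Hodge structure are complex and polarized.

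\section{General remarks}

\subsection{A curve \emph{vs.}\ its covers}\label{subsect:covers}
Let $p\colon X'\to X$ be a cover. Then $G^\circ(p^*E)=G^\circ(E)$, and $G(p^*E)$ is connected for a suitable $p$. A connection is semisimple exactly when its Galois group is reductive, so $E$ is semisimple if and only if $p^*E$ is.

A correspondence on $X'$ is a symmetry of $p^*E$ if and only if its image is a symmetry of $E$. Each correspondence on $X$ has finitely many lifts to $X'$, and at least one. A form invariant under $Z$ pulls back to a form invariant under all lifts of $Z$. We may thus replace $X$ by a cover in Theorem \ref{thm:main}, and we shall do so freely.

\subsection{Composition of symmetries}
If $Z_1,Z_2$ are symmetries of $E$, then so are the transpose of $Z_1$ and every component of
\[
\{(x,z)\mid (x,y)\in Z_1 \text{ and } (y,z)\in Z_2\text{ for some }y\}.
\]
Indeed, the two isomorphisms can be composed on a common cover.

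\begin{lemma}\label{lemma:core}
If $\rS(E)$ is finite, then some form is invariant under all of $\rS(E)$.
\end{lemma}
\begin{proof}
The union of the symmetries is an equivalence relation whose general class has some finite cardinality $N$. Sending a general point to its class defines an invariant rational map $X\dashrightarrow\operatorname{Sym}^NX$. It is non-constant because the class of $x$ contains $x$. Hence there is a non-constant invariant function $w$, and $dw$ is an invariant form.
\end{proof}

\subsection{Automorphic connections}
The commensurator of $\Gamma$ in $\PSL_2(\R)$ consists of the elements induced by units of $B$ with positive norm at the split place \cite{Bor}. For such an element $a$, the \emph{Hecke correspondence} $T_a$ is the closure in $Y_\Gamma\times Y_\Gamma$ of the image of the graph of $a\colon\HH\to\HH$.

\begin{lemma}\label{lemma:Hecke}
Let $\rV$ be an automorphic connection on $Y_\Gamma$.
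\begin{enumerate}[$(i)$]
\item There are infinitely many Hecke correspondences, and they are symmetries of $\rV$.
\item A correspondence on $Y_\Gamma$ which contains the image of an open piece of the graph of some $a\in\PSL_2(\R)$ is a Hecke correspondence.
\item $\rV$ is of geometric origin.
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ The group $\Gamma$ has infinite index in its commensurator, while each double coset is a finite union of cosets. Conjugation by a unit $a$ of $B$ is an inner automorphism of $H_\C$. So for a representation $r$ of $H_\C$, the representations $\gamma\mapsto r(\gamma)$ and $\gamma\mapsto r(a\gamma a^{-1})$ of $\Gamma\cap a^{-1}\Gamma a$ are isomorphic.

$(ii)$ By analytic continuation the correspondence contains the image of the whole graph. Its fibers over both factors are finite. Looking at a very general point, we see that $\Gamma a\Gamma$ is a finite union of left cosets and of right cosets. Thus $a$ commensurates $\Gamma$.

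$(iii)$ Over some finite \'etale cover of $\Gamma\backslash\HH$ there is an abelian scheme whose first cohomology comes from a faithful representation of $H$; see \cite[\S6]{Del71}. This representation is self-dual, so every irreducible representation of $H_\C$ occurs in one of its tensor powers. Finally, being of geometric origin descends along a cover $p$, because $\rV$ is a summand of $p_*p^*\rV$.
\end{proof}

\section{Symmetries with an invariant form}\label{sect:with}

This section is devoted to the following statement.

\begin{prop}\label{prop:noform}
Let $E$ be a semisimple connection such that $G^\circ(E)$ is not solvable. Then any form is invariant under only finitely many symmetries of $E$.
\end{prop}

We reduce it to the case of translations on a one-dimensional group. The reduction uses generalized Jacobians, in the manner of Hrushovski and Itai \cite{HI}.

\begin{lemma}\label{lemma:group}
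Let $\omega$ be a non-zero meromorphic $1$-form on $X$, invariant under an infinite set $S$ of correspondences. Then there are a connected algebraic group $A$ of dimension one and a non-constant rational map $\phi\colon X\dashrightarrow A$ such that $\phi(x)-\phi(y)$ is constant on each $Z\in S$.
\end{lemma}
\begin{proof}
By \cite[Chapter V]{Ser}, we have $\omega=\phi^*\alpha$, where $\phi$ is a rational map to a connected commutative algebraic group $A$, the differences of points in its image generate $A$, and $\alpha$ is a translation-invariant $1$-form. Dividing $A$ by the largest connected subgroup on which $\alpha$ vanishes, we may assume that this subgroup is trivial.

Then $\alpha$ does not vanish on any irreducible curve $C\subset A$. Indeed, the subgroup generated by the differences of points of $C$ is dominated by some power $C^{2N}$, and the pull-back of $\alpha$ to $C^{2N}$ is a signed sum of its pull-backs to the factors.

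Put $\delta(x,y)=\phi(x)-\phi(y)$. The form $\delta^*\alpha$ restricts to $f^*\omega-g^*\omega=0$ on each $Z\in S$, so $\delta$ is constant on $Z$. A rational map from a surface which contracts infinitely many curves has image of dimension at most one. Hence the images of $d\phi_x$ and $d\phi_y$ in $\Lie A$ coincide for general $x$ and $y$. These images span $\Lie A$, and therefore $\dim A=1$.
\end{proof}

For $\mathbf G_a$ and $\mathbf G_m$, the next lemma is close to results in \cite{SS}. We include the proof.

\begin{lemma}\label{lemma:translation}
Let $M$ be an irreducible connection on a connected one-dimensional algebraic group $A$. If $M$ is isomorphic to its translate by $t$ for infinitely many $t\in A$, then $M$ has rank one.
\end{lemma}
\begin{proof}
These $t$ form an infinite subgroup $T$. The non-removable singularities of $M$ in $A$ form a finite $T$-stable set, which must be empty. If $A$ is an elliptic curve, we are done since $\pi_1(A)$ is abelian.

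Let $A=\mathbf G_m$. The exponential parts of $M$ at $0$ form a finite set of polynomials in $z^{-1/N}$ without constant term. This set is stable under $z^{1/N}\mapsto t^{1/N}z^{1/N}$ for $t\in T$. A non-zero polynomial has an infinite orbit, so all exponential parts vanish. The same holds at $\infty$. Thus $M$ is regular singular, and we conclude as before.

Let $A=\mathbf G_a$. Suppose that $Q=c_sz^s+\cdots$ is an exponential part at $\infty$ of degree $s>1$. The coefficient of $z^{s-1}$ in $Q(z+t)$ is $c_{s-1}+sc_st$, which takes infinitely many values for $t\in T$. This is impossible, so all exponential parts have degree at most one. After tensoring with the connection of a suitable $e^{cz}$, one of them has degree less than one. The index formula \cite[II.6.21]{Del70} now gives
\[
\dim H^0_{\rm dR}(\mathbf A^1,M)-\dim H^1_{\rm dR}(\mathbf A^1,M)=\operatorname{rank}M-\operatorname{Irr}_\infty M>0.
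\]
The twisted connection has a non-zero horizontal section. Being irreducible, it has rank one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noform}]
Suppose that $q$ is invariant under infinitely many symmetries. After passing to a cover, $G(E)$ is connected and $q=\omega^k$ for a meromorphic $1$-form $\omega$. The Lie algebra of $G(E)$ defines a subconnection $\mathfrak g_E\subset\operatorname{End}E$, whose formation commutes with covers. Its simple ideals $\mathfrak s_1,\dots,\mathfrak s_r$ are subconnections which stay irreducible on every cover, and $r\geq1$. An isomorphism $f^*E\simeq g^*E$ induces isomorphisms of connections in Lie algebras $f^*\mathfrak s_i\simeq g^*\mathfrak s_{\sigma(i)}$, for some permutation $\sigma$. We also have $f^*\omega=\zeta g^*\omega$ with $\zeta^k=1$.

Infinitely many of our symmetries $Z$ have the same pair $(\sigma,\zeta)$. Fix one of them, $Z_0$, and for each $Z$ choose a component $Z'$ of the composite of $Z$ with the transpose of $Z_0$. Since $Z$ is a component of the composite of $Z'$ with $Z_0$, the map $Z\mapsto Z'$ is finite-to-one. Writing $\mathfrak s=\mathfrak s_1$, we obtain an infinite set $S$ of correspondences with $f^*\omega=g^*\omega$, each having on some cover a horizontal Lie algebra isomorphism
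\[
u\colon f^*\mathfrak s\xrightarrow{\ \sim\ }g^*\mathfrak s.
\]
By Schur's lemma two such isomorphisms differ by a scalar, which is $1$ because they respect the bracket. So $u$ is unique, and it descends to the function field of the correspondence itself.

Let $\phi\colon X\dashrightarrow A$ be given by Lemma \ref{lemma:group}, and let $t_Z$ be the value of $\phi(x)-\phi(y)$ on $Z\in S$. Each value is taken by finitely many $Z$. Consider the connection $\phi_*\mathfrak s$ on $A$. On a Galois closure of $\phi$ it is a direct sum of conjugates of $\mathfrak s$. It is therefore semisimple, with no constituent of rank one.

Pull-back by $f$, followed by $u$ and by the trace of $g$, is a morphism from the translate of $\phi_*\mathfrak s$ by $t_Z$ to $\phi_*\mathfrak s$. At a general point $a\in A$ it is a block matrix
\[
\bigoplus_{\phi(x)=a+t_Z}\mathfrak s_x\longrightarrow\bigoplus_{\phi(y)=a}\mathfrak s_y,
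\]
whose $(x,y)$-block is an isomorphism if $(x,y)\in Z$ and zero otherwise. This morphism is non-zero. So the translate by $t_Z$ of some irreducible constituent of $\phi_*\mathfrak s$ is again a constituent. There are finitely many constituents and infinitely many $t_Z$, so one constituent is invariant under infinitely many translations. This contradicts Lemma \ref{lemma:translation}.
\end{proof}

\section{Symmetries without invariant forms}\label{sect:without}

Throughout this section, $E$ is a semisimple connection of rank $n$ on $X$, and $S\subset\rS(E)$ is a subset such that \emph{no form is invariant under all members of $S$}. For each $Z\in S$ we fix a cover $\tilde Z$ on which $f^*E\simeq g^*E$.

\subsection{Regularity}

\begin{prop}\label{prop:regular}
The connection $E$ is regular singular, with quasi-unipotent local monodromies.
\end{prop}
\begin{proof}
In a basis of $E$, write $\nabla=d+\Omega$, where the entries of $\Omega$ lie in $H^0(X,K_X(D))$ for an effective divisor $D$. The spaces $H^0(X,K_X(D)^{\otimes k})$, $1\leq k\leq n$, are finite-dimensional. So there is a finite subset $S_1\subset S$ for which the maps $f^*-g^*$ are jointly injective on each of them.

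Spread out $X$, $D$, $\Omega$, and the covers and isomorphisms attached to $S_1$, over a smooth $\Z$-algebra of finite type contained in $\C$. After localizing this algebra, the joint injectivity persists at every closed point, and the maps $f,g$ are separable there.

Work at such a point, of characteristic $p$. For a local coordinate $x$, let $c_k$ be the $k$-th coefficient of the characteristic polynomial of the $p$-curvature $\nabla(\partial_x)^p$. This endomorphism is horizontal, so $c_k$ is a $p$-th power. As the $p$-curvature is $p$-linear in the vector field, the expression
\[
b_k=c_k^{1/p}\,(dx)^k
\]
does not depend on $x$, and it commutes with separable pull-back. At a point where $D$ has multiplicity $m$, the matrix of $\nabla(\partial_x)^p$ has a pole of order at most $pm$. Hence $b_k$ is a section of $K_X(D)^{\otimes k}$. It is invariant under $S_1$, so it vanishes.

Thus the $p$-curvature is nilpotent at every closed point. By Katz \cite[Theorem 13.0]{Kat}, a connection with this property is regular singular with quasi-unipotent local monodromies.
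\end{proof}

\subsection{Integrality}
Let $L$ be the local system of $E$ on a dense open subset $U\subset X$. In the $\GL_n$-character variety of $\pi_1(U)$, consider the closed subvariety $M$ defined by
\[
\tr\rho(f_*\gamma)=\tr\rho(g_*\gamma),\qquad Z\in S,\quad\gamma\in\pi_1(f^{-1}U\cap g^{-1}U),
\]
where the preimages are taken in $\tilde Z$. It is defined over $\Q$ and contains $L$. The images of $f_*$ and $g_*$ have finite index, so pull-back preserves semisimplicity. The points of $M$ are therefore the semisimple local systems whose two pull-backs to every $\tilde Z$ are isomorphic. Proposition \ref{prop:regular} applies to each of them, so they all have quasi-unipotent local monodromies.

We use the following consequence of the theory of harmonic maps to buildings. It goes back to Gromov--Schoen \cite{GS} and Jost--Zuo \cite{JZ}. For independence of choices and functoriality, see \cite[\S3.3]{Eys} in the compact case and \cite{BBT}, \cite{DM} in the quasi-projective case.

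\begin{thm}\label{thm:buildings}
Let $k$ be a finite extension of $\Q_p$ and let $\rho\colon\pi_1(U)\to\GL_n(k)$ be semisimple, with quasi-unipotent local monodromies. The isomorphism class of $\rho$ determines meromorphic sections $q_j(\rho)$ of $K_X^{\otimes j}$, $1\leq j\leq n$. They are compatible with shrinking $U$ and with pull-back along covers, and they all vanish if and only if $\rho$ has bounded image.
\end{thm}

Here $q_j(\rho)$ is the $j$-th elementary symmetric function of $\partial u_1,\dots,\partial u_n$, where $(u_1,\dots,u_n)$ is the local expression, in an apartment, of an equivariant harmonic map of finite energy to the building of norms on $k^n$.

\begin{prop}\label{prop:integral}
The variety $M$ is finite, and the traces of its points are algebraic integers.
\end{prop}
\begin{proof}
A point of $M(\overline\Q_p)$ is a semisimple representation $\rho$ over a finite extension of $\Q_p$. Its local monodromies are quasi-unipotent, as one sees by embedding that field in $\C$. The sections $q_j(\rho)$ are invariant under $S$, hence zero, and $\rho$ is bounded.

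So each function $\rho\mapsto\tr\rho(\gamma)$ takes only integral values on $M(\overline\Q_p)$, for every $p$. Its image is a constructible subset of the affine line defined over $\Q$. It must be finite and consist of algebraic integers. Finitely many trace functions generate the coordinate ring of $M$, so $M$ is finite.
\end{proof}

\subsection{Hodge structures}
A harmonic metric on a local system on $U$ is \emph{tame and purely imaginary} if the eigenvalues of its Higgs field have at most logarithmic poles, with purely imaginary residues. This condition is stable under pull-back. A local system admits such a metric if and only if it is semisimple, and the metric is then unique up to automorphisms of the local system; see \cite{Sim90} and \cite[Theorem 25.28]{MocT}.

\begin{prop}\label{prop:VHS}
Every point of $M(\C)$ underlies a variation of Hodge structure.
\end{prop}
\begin{proof}
We follow \cite[\S4]{Sim92}. Give $N\in M(\C)$ a metric as above, and write its connection as $\nabla^u+\theta+\theta^*$, with $\nabla^u$ unitary and $\theta$ the Higgs field. By uniqueness, the isomorphisms $f^*N\simeq g^*N$ may be taken to be isometries. They then respect $\nabla^u$ and $\theta$. The coefficients of the characteristic polynomial of $\theta$ are meromorphic and invariant under $S$, so $\theta$ is nilpotent.

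For $|t|=1$, let $N_t$ be the local system of the flat connection $\nabla^u+t\theta+\bar t\theta^*$. The same metric is harmonic for $N_t$, and it is tame and purely imaginary since $t\theta$ is nilpotent. Hence $N_t$ is semisimple, and the same isometries show that $N_t\in M$. The map $t\mapsto N_t$ is continuous and $M$ is finite, so $N_t\simeq N$.

Take $t$ of infinite order. By uniqueness again, there is a unitary $\nabla^u$-parallel automorphism $v$ with $v\theta v^{-1}=t\theta$. Then $\theta$ maps the $\lambda$-eigenbundle of $v$ to the $t\lambda$-eigenbundle. Numbering the eigenvalues within each coset of $t^\Z$ gives the Hodge decomposition.
\end{proof}

\begin{cor}\label{cor:lattice}
There is a representation $\rho\colon\pi_1(U)\to\GL_N(\Z)$ whose complexification $\mathbf L$ is a direct sum of Galois conjugates of $L$, including $L$. The identity component of the Zariski closure of its image is semisimple. In particular, $G^\circ(E)$ is semisimple.
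\end{cor}
\begin{proof}
By Proposition \ref{prop:integral}, $L$ is defined over a number field $k$ and has integral traces. The trace form is non-degenerate on the semisimple $k$-algebra spanned by the monodromy. So the $\mathcal O_k$-algebra spanned by the monodromy is a finite module, and it preserves a lattice. Restriction of scalars gives $\rho$.

All Galois conjugates of $L$ lie in $M$, so $\mathbf L$ underlies a variation of Hodge structure. Pass to a cover on which the Zariski closure is connected, and let $T$ be its largest torus quotient. A character of $T_\C$ gives a rank one summand of a tensor construction on $\mathbf L$. This summand is a variation of Hodge structure \cite[1.13]{Del87}, hence unitary. The image of the monodromy in $T(\R)$ is thus bounded. It is also discrete, since it lies in an arithmetic subgroup, and it is Zariski dense. Therefore $T$ is trivial.
\end{proof}

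\section{Shimura curves}\label{sect:Shimura}

We now prove the results of the introduction. In \S\ref{subsect:period} and \S\ref{subsect:arith}, we assume that $E$ satisfies condition $(i)$ of Theorem \ref{thm:main}. By Proposition \ref{prop:noform}, the results of \S\ref{sect:without} apply with $S=\rS(E)$.

\subsection{The period map}\label{subsect:period}
Let $\rho$ and $\mathbf L$ be as in Corollary \ref{cor:lattice}. Let $\Lambda\subset\GL_N(\Z)$ be the image of $\rho$, and let $\mathbf H$ be its Zariski closure over $\Q$. Since $\mathbf L$ is a sum of points of $M$, every symmetry of $E$ is a symmetry of $\mathbf L$. After passing to a cover, we may assume that:
\begin{itemize}
\item $\Lambda$ is torsion-free, and $\mathbf H$ is connected, semisimple and non-trivial;
\item $U$ is the complement of the set of points with non-trivial local monodromy.
\end{itemize}
For the second point, recall that a variation of Hodge structure extends across a puncture with trivial monodromy \cite[(4.11)]{Sch}.

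Write $\mathbf L=\bigoplus L_j$ with $L_j$ irreducible. Each $L_j$ stays irreducible on every cover. It carries a variation of Hodge structure, unique up to a shift of the indices and a rescaling of the polarization \cite[1.13]{Del87}. We normalize the lowest Hodge index of each $L_j$ to be $0$, and give $\mathbf L$ the direct sum structure. For $Z\in\rS(E)$, the summands $f^*L_j$ and $g^*L_j$ agree up to a permutation on a cover of $Z$. By uniqueness,
\begin{equation}\label{eq:isoVHS}
f^*\mathbf L\simeq g^*\mathbf L\quad\text{as polarized variations of Hodge structure.}
\end{equation}

Let $\mathsf G\subset\GL_N(\C)$ be the unitary group of the (indefinite) polarization and let $\rD$ be the period domain. The group $\mathsf G$ acts properly on $\rD$, and its discrete torsion-free subgroup $\Lambda$ acts freely.

\begin{lemma}\label{lemma:image}
The period map $U\to\Lambda\backslash\rD$ is proper and non-constant. The normalization $Y^\circ$ of its image is a hyperbolic algebraic curve, and the induced map $\pi\colon U\to Y^\circ$ is finite.
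\end{lemma}
\begin{proof}
The map is non-constant because $\Lambda$ is infinite. Properness is due to Griffiths \cite[\S9]{Gri}. By the Schwarz lemma, the images of small circles around a puncture have length tending to zero. If infinitely many of these images met a fixed compact set, one of them would be contractible, and the local monodromy would be trivial.

The image is thus a closed analytic curve, and $\pi$ is a finite holomorphic map. It ramifies only at zeros of the Higgs field. These are finite in number, since the Hodge filtration is algebraic \cite[(4.13)]{Sch}. Away from finitely many points, $Y^\circ$ is therefore the quotient by a finite group of a finite unramified cover of a Zariski open subset of $U$. So $Y^\circ$ and $\pi$ are algebraic. Finally, $\pi_1(Y^\circ)$ surjects onto the non-solvable group $\Lambda$, so $Y^\circ$ is hyperbolic.
\end{proof}

Write $Y^\circ=\Delta\backslash\HH$, where $\Delta\subset\PSL_2(\R)$ is a lattice, and let $Y$ be the smooth compactification. We still write $\rho$ for the surjection $\Delta\to\Lambda$. Let $\Phi\colon\HH\to\rD$ be the $\rho$-equivariant lift of $Y^\circ\to\Lambda\backslash\rD$. Consider the closed subgroup
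\[
P=\{(a,\gamma)\in\PSL_2(\R)\times\mathsf G\mid\Phi\circ a=\gamma\circ\Phi\},
\]
and let $\Sigma$ be its image in $\PSL_2(\R)$. Since $\mathsf G$ acts properly, the projection $P\to\PSL_2(\R)$ is proper. So $\Sigma$ is closed, and the kernel $K$ of $P\to\Sigma$ is compact.

\begin{prop}\label{prop:homogeneous}
For every $Z\in\rS(E)$, the curve $(\pi\times\pi)(Z)\subset Y\times Y$ contains the image of the graph of an element of $\Sigma$. Moreover, $\Sigma=\PSL_2(\R)$.
\end{prop}
\begin{proof}
As $\rho$ is onto $\Lambda$, the set $W=\Phi(\HH)$ is the full preimage in $\rD$ of the image of the period map. It is a closed irreducible analytic curve, with normalization $\ker(\rho)\backslash\HH$.

Near a general point, $Z$ is the graph of a biholomorphism $\varphi$ between two small discs in $U$. Let $s,s'$ be lifts of $\pi$ to $\HH$ over these discs. By \eqref{eq:isoVHS}, there is $\gamma\in\mathsf G$ such that
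\[
\Phi\circ s'\circ\varphi=\gamma\circ\Phi\circ s.
\]
The irreducible curves $\gamma W$ and $W$ then have a disc in common, so they are equal. The automorphism $\gamma$ of $W$ lifts to the normalization, and from there to an automorphism $a$ of $\HH$. We have $(a,\gamma)\in P$. The maps $s'\circ\varphi$ and $a\circ s$ agree in $W$, hence in its normalization, hence in $Y^\circ$. The first assertion follows by analytic continuation.

The group $\Sigma$ contains the lattice $\Delta$. If it were discrete, $\Delta$ would have finite index in it, and the graphs of its elements would have finitely many images in $Y\times Y$. Then $\rS(E)$ would be finite. Hence $\Lie\Sigma\neq0$. This subspace of $\mathfrak{sl}_2(\R)$ is stable under the Zariski dense subgroup $\Delta$, so it is everything.
\end{proof}

\subsection{Arithmeticity}\label{subsect:arith}

\begin{lemma}\label{lemma:factor}
The Lie algebra of $\mathbf H(\R)$ is the direct sum of $\mathfrak{sl}_2(\R)$ and a compact Lie algebra. For $\delta\in\Delta$, the element $\rho(\delta)$ acts on the first summand by $\operatorname{Ad}(\delta)$.
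\end{lemma}
\begin{proof}
By Proposition \ref{prop:homogeneous}, $P$ is an extension of $\PSL_2(\R)$ by the compact group $K$. A connected group acts on a compact normal subgroup by inner automorphisms, and central extensions of $\mathfrak{sl}_2(\R)$ split. So $\Lie P=\mathfrak{sl}_2(\R)\oplus\Lie K$ as a direct sum of ideals. The first is the only non-compact simple ideal. It is therefore stable under $P$, and $(a,\gamma)$ acts on it by $\operatorname{Ad}(a)$.

Integrate the projection of this ideal to $\Lie\mathsf G$ into a representation $\iota\colon\SL_2(\R)\to\mathsf G$, and view $K$ as a subgroup of $\mathsf G$. The two commute, and
\[
\Lambda\subset\iota(\SL_2(\R))\cdot K.
\]
The right-hand side has finite index in the group of real points of a real algebraic group. Hence $\Lie\mathbf H(\R)$ is a semisimple subalgebra of $d\iota(\mathfrak{sl}_2(\R))\oplus\Lie K$. It is not compact, because $\Lambda$ is infinite and discrete. Any non-compact simple ideal of it projects to zero in $\Lie K$, so it equals $d\iota(\mathfrak{sl}_2(\R))$. This proves the first assertion. The second holds because $(\delta,\rho(\delta))\in P$.
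\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication $(ii)\Rightarrow(i)$ follows from Lemma \ref{lemma:Hecke}$(i)$ and \S\ref{subsect:covers}.

Assume $(i)$. The image of $\Lambda$ in a $\Q$-simple quotient of $\mathbf H$ is Zariski dense and lies in an arithmetic subgroup. So no such quotient has a compact group of real points. By Lemma \ref{lemma:factor}, $\mathbf H$ is almost $\Q$-simple with a single non-compact real factor, of type $\SL_2(\R)$. Its simply connected cover is thus the group $H$ attached to a quaternion algebra over a totally real field, split at exactly one real place.

Let $\Gamma_1\subset H(\Q)$ be a torsion-free arithmetic subgroup. It maps isomorphically onto an arithmetic subgroup of $\mathbf H(\Q)$, by \cite{Bor}. So on some subgroup $\Delta_1\subset\Delta$ of finite index, $\rho$ lifts to a homomorphism $\Delta_1\to\Gamma_1$. Let $\Gamma$ be its image. By Lemma \ref{lemma:factor}, the composite
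\[
\Delta_1\to\Gamma_1\to\PSL_2(\R)
\]
is the inclusion, for a suitable identification at the split place. Thus $\Gamma$ acts on $\HH$ as the lattice $\Delta_1$. It therefore has finite index in $\Gamma_1$ and is arithmetic.

The Shimura curve $Y_\Gamma$ is a cover of $Y$, and on it $\mathbf L$ comes from the representation $H\to\mathbf H\subset\GL_N$. Since $\Gamma$ is Zariski dense in $H$, the summand $L$ comes from a subrepresentation of $H_\C$. It defines an automorphic connection $\rV$. Let $X'$ be the normalization of a component of $X\times_YY_\Gamma$. The pull-backs of $E$ and $\rV$ to $X'$ are regular singular and have the same monodromy, so they are isomorphic. This proves $(ii)$.

The description of the symmetries follows from Proposition \ref{prop:homogeneous} and parts $(i)$ and $(ii)$ of Lemma \ref{lemma:Hecke}.
\end{proof}

\begin{rmk}[Scope of the theorem]
The assumption on $G^\circ(E)$ is needed. For irrational $\alpha$, the connection of $x^\alpha$ is preserved by all the maps $x\mapsto cx$, and its local monodromy is not quasi-unipotent. These maps fix $dx/x$, so the same example shows that the hypothesis of Theorem \ref{thm:geom} is needed. If $E$ is not semisimple, its symmetries are also symmetries of its semisimplification, to which Theorem \ref{thm:main} applies. We do not determine the possible extensions.
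\end{rmk}

\subsection{Geometric origin}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Let $Z$ be a symmetry with no invariant form. Corollary \ref{cor:lattice}, applied with $S=\{Z\}$, shows that $G^\circ(E)$ is semisimple. If this group is trivial, then $E$ becomes trivial on a cover and is of geometric origin. Otherwise it is not solvable. By Lemma \ref{lemma:core}, the set $\rS(E)$ is infinite. We conclude by Theorem \ref{thm:main} and Lemma \ref{lemma:Hecke}$(iii)$.
\end{proof}

\subsection{Application to Schwarzian equations}\label{subsect:Schwarz}
Let $E$ be the connection on $\mathbf P^1$ attached to $\psi''+\frac12R\psi=0$, and write $\{\tau,y\}$ for the Schwarzian derivative of $\tau$ with respect to $y$. The non-constant solutions of \eqref{eq:Schwarz} are the local inverses of the functions $\tau$ with $\{\tau,y\}=R$. For such a $\tau$, a basis of solutions of the linear equation is given by $(d\tau/dy)^{-1/2}$ and $\tau\,(d\tau/dy)^{-1/2}$.

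\begin{proof}[Proof of Theorem \ref{thm:Schwarz}]
On a special curve, suitable branches of $\tau\circ f$ and $\tau\circ g$ coincide. The two pulled-back solution spaces then differ by the algebraic factor $(dy_1/dy_2)^{1/2}$. So special curves are symmetries of $E$.

Suppose that there are infinitely many. Take $p\colon X'\to\mathbf P^1$ and $\pi\colon X'\to Y_\Gamma$ as in Theorem \ref{thm:main}, and let $\tau_\Gamma$ be a local lift of $\pi$ to $\HH$. The Schwarzian $\{\tau_\Gamma,y\}$ is a rational function on $X'$, so
\[
q=\{\tau,\tau_\Gamma\}\,d\tau_\Gamma^2=\bigl(R-\{\tau_\Gamma,y\}\bigr)\,dy^2
\]
is a meromorphic quadratic differential on $X'$. Let $Z$ be a lift to $X'$ of a special curve. On $Z$, the functions $\tau\circ f$ and $\tau\circ g$ differ by a M\"obius transformation. So do $\tau_\Gamma\circ f$ and $\tau_\Gamma\circ g$, because $Z$ lies over a Hecke correspondence. Hence $f^*q=g^*q$. By Proposition \ref{prop:noform}, $q=0$. Thus $y$, viewed as a function of $\tau_\Gamma$, solves \eqref{eq:Schwarz}, and it is algebraic over $\C(Y_\Gamma)$.

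Conversely, let $y(t)$ be a non-constant solution algebraic over $\C(Y_\Gamma)$, and let $X'$ be the curve with function field $\C(Y_\Gamma)(y)$. For $a$ in the commensurator, every branch of $y(at)$ is a solution. So any lift of $T_a$ to $X'$ maps onto a special curve. The maps from $X'$ to $Y_\Gamma$ and to $\mathbf P^1$ are finite, and we obtain infinitely many special curves.

The last assertion follows from the results of \cite{CFN} and \cite{BCFN} recalled in the introduction.
\end{proof}

\subsection{Application to functional equations}\label{subsect:functional}

\begin{proof}[Proof of Corollary \ref{cor:functional}]
Let $\mathcal P$ be the field of formal Puiseux series, and let $\bar k\subset\mathcal P$ be the algebraic closure of $\C(x)$. After choosing compatible roots of $\varphi$, substitution of $\varphi$ defines an automorphism $\sigma$ of $\mathcal P$. It preserves $\bar k$ and obeys the chain rule.

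Let $N\subset\mathcal P$ be the $\bar k$-span of all derivatives of the series $\sigma^jh$, $j\geq0$. Each $\sigma^jh$ satisfies a linear differential equation over $\bar k$, and the functional equation shows that finitely many of them span the others. Hence $N$ is finite-dimensional. It is stable under $d/dx$ and under $\sigma$, which acts on it bijectively.

The differential module $N$ descends to a connection $E$ on a curve $X$ with $\C(x)\subset\C(X)\subset\bar k$. The inclusion and $\sigma^j$ are two embeddings of $\C(X)$ in $\bar k$, and they define a symmetry $Z_j$ of $E$. The series $\varphi^{\circ j}$ are pairwise distinct and a correspondence has finitely many branches, so there are infinitely many distinct $Z_j$.

If $G^\circ(E)$ is solvable, then $h$ is Liouvillian \cite[Theorem 1.43]{vdPS}. Otherwise Theorem \ref{thm:main} applies to the semisimplification of $E$. Embed the function field of the resulting cover $X'$ in $\bar k$. The correspondence on $X'$ defined by $\sigma$ lifts $Z_1$, so it lies over a Hecke correspondence. The map $\pi\colon X'\to Y_\Gamma$ is the required algebraic function.
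\end{proof}

\end{document}
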